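\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathsf N}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Soliton resolution in the quarter plane]{Soliton resolution for the sine-Gordon equation in the quarter plane with nonintegrable boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the sine-Gordon equation in the quarter plane for large time, with no decay assumption on the boundary values. In the first part, no boundary condition is imposed. We prove that every solution of bounded energy splits into a state attached to the boundary, separating clusters of kinks and breathers, and a uniformly small remainder. The eigenvalues of the solitons of positive speed, and the distribution of the radiation over positive speeds, are independent of the sequence of times considered. In the second part, we impose $u_x(0,t)=W'(u(0,t))$ with $W$ entire. Unless $W$ is one of the integrable potentials of Ghoshal and Zamolodchikov, the solution converges near the boundary to a static solution. This gives soliton resolution for all finite-energy solutions of the nonintegrable Robin problem $u_x=hu$, $h>0$. It also shows that, among entire boundary potentials, only the integrable ones can carry a boundary breather.
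\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
On the line, the inverse scattering transform describes the long-time behavior of the sine-Gordon equation
\begin{equation}\label{sg}
u_{tt}-u_{xx}+\sin u=0
\end{equation}
in great detail: generic, sufficiently localized data break up into kinks, breathers, and radiation \cite{CVZ,CLL}. For the quarter plane $\{x\ge0,\ t\ge0\}$, a Riemann--Hilbert formulation was found by Fokas and Its \cite{FI,F02}, and Huang and Lenells \cite{HL} derived from it asymptotic formulas in all sectors. Their theorems assume that both $u(0,t)$ (mod $2\pi$) and $u_x(0,t)$ decay rapidly. A well-posed problem prescribes only one relation between these functions, so this is an assumption on the unknown solution.

The difficulty is clearest for the conservative boundary conditions
\begin{equation}\label{bc}
u_x(0,t)=W'(u(0,t)).
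\end{equation}
The potentials of Ghoshal and Zamolodchikov,
\begin{equation}\label{GZ}
W(u)=c_0+c_1\cos\frac u2+c_2\sin\frac u2,
\end{equation}
preserve integrability \cite{GZ,SSW,F04}. Two basic conditions lie outside this family: the Robin condition $u_x=hu$, $h\neq0$, and the condition $u_x=H\neq0$, which models a Josephson junction in a magnetic field. Arthur, Dorey, and Parini \cite{ADP} found numerically that a kink hitting a Robin boundary creates and destroys solitons, with a very sensitive dependence on its speed. Their analysis presumes that no everlasting boundary breather forms, and that the reflected field consists of the excitations of the equation on the line. Antonopoulou and Kamvissis \cite{AK26} single out this problem as one to which the inverse methods do not apply. The rigorous large-time results that we know for nonlinearizable half-line problems concern the nonlinear Schr\"odinger equation, with an integrable boundary condition perturbed by a forcing that decays in time \cite{AK15,DN,ACK}. In \eqref{bc} the perturbation is permanent and need not be small.

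We have two goals. The first is to describe \emph{all} quarter-plane solutions whose energy
$$E[u](t)=\int\Big(\frac12u_t^2+\frac12u_x^2+1-\cos u\Big)dx$$
stays bounded, whatever happens at $x=0$. The second is to determine the state left at the boundary under \eqref{bc}. In terms of the sectors of \cite{HL}, the outcome is as follows.
\begin{enumerate}[$-$]
\item In Sectors I and II ($x/t\ge1-o(1)$), the solution tends to the vacuum.
\item In Sector III ($0<x/t<1$), it consists of kinks and breathers with a fixed set of eigenvalues, and of radiation with a limiting distribution of speeds.
\item In Sector IV ($x/t\to0$), it consists of a boundary state and of soliton clusters of speed zero that drift away. If \eqref{bc} holds with $W$ entire and not of the form \eqref{GZ}, the boundary state is static.
\end{enumerate}
Theorems \ref{resth} and \ref{radth} concern the first goal, and Theorems \ref{bdth} and \ref{robinth} the second. They need no smallness, weights, or spectral assumptions.

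The results have limits. They give neither a rate of convergence nor the phase of the radiation. For the clusters of speed zero, we do not prove that the eigenvalues are independent of the sequence of times, and we do not exclude multiple eigenvalues or their infinite-order limits.

The proof starts from a bound on the transfer matrix of the Lax pair between two points, which is uniform in their distance (Lemma \ref{key}). Between two distant points near which $u$ has almost the same shape, the normalized transfer matrix is almost a projection. The bound forces the limiting projection to be orthogonal on the real axis, so it continues analytically across that axis. Away from the boundary, this makes every limit of $u$ a pure soliton solution. At the boundary, it makes the boundary values of every limit meromorphic in $t$, and their singularities are compatible with \eqref{bc} only in the case \eqref{GZ}.

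Several ideas come from elsewhere. That limits at infinity are reflectionless is the theme of Remling's theorem \cite{R}; see \cite{Ko} for the KdV flow. Komech and Komech \cite{KK} prove global attraction for a \emph{linear} field with a point nonlinearity by classifying the nonradiating solutions. Where they use the Titchmarsh theorem, we use a tau function in the manner of Segal and Wilson \cite{SW} and a Painlev\'e-type analysis \cite{WTC}. Contractive eigenfunctions are familiar from the $SU(2)$ nonlinear Fourier transform \cite{Ts}, and idempotent limits from \cite{dLG}. Section \ref{decsec} follows the usual concentration-compactness scheme.

\subsection{Organization of the paper}
Section \ref{specsec} defines the spectral functions and the soliton clusters. The theorems are stated in Section \ref{mainsec}. Sections \ref{keysec}--\ref{decsec} prove Theorem \ref{resth}, and Sections \ref{radsec} and \ref{bdsec} prove Theorems \ref{radth} and \ref{bdth}.

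\subsection{Notation}
\begin{enumerate}[$-$]
\item A point $X=(x,t)$ has null coordinates $\xi=t+x$ and $\eta=t-x$. We set $p=u_x+u_t$ and $q=u_x-u_t$. A superscript $v$ marks a quantity formed from a solution $v$.
\item The spectral parameter is $k$, and $y=\im k$. We write $\C_+=\{y>0\}$, $D_2=\C_+\cap\{|k|<1\}$, and $\hat\C=\C\cup\{\infty\}$.
\item $\theta_1=\frac14(k-\frac1k)$, $\theta_2=\frac14(k+\frac1k)$, and $\theta(X)=\theta_1x+\theta_2t=\frac14(k\xi+\eta/k)$.
\item $k_0=k_0(\zeta)$ equals $\sqrt{(1-\zeta)/(1+\zeta)}$ for $0\le\zeta<1$, and $0$ for $1\le\zeta\le\infty$.
\item $\sigma_j$ are the Pauli matrices and $e_1,e_2$ is the standard basis. $\|\cdot\|$ is the operator norm and $\dagger$ the adjoint. We put $G(u)=e^{-iu\sigma_2/2}$ and $\N(u)=G\sigma_3G^{-1}=\sigma_3\cos u+\sigma_1\sin u$.
\item A matrix function is \emph{inner} if it is analytic and bounded in $\C_+$, with unitary boundary values a.e. Its norm is then at most one.
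\end{enumerate}

\section{Spectral functions}\label{specsec}

\subsection{Lax pair}
A \emph{solution of bounded energy} in the quarter plane, the half-plane $\{x\ge0\}$, or the plane is a real distributional solution of \eqref{sg} with $E[u](t)\le E_0$ for all $t$, such that $(u,u_t)$ is continuous in $t$ with values in $H^1\times L^2$ of each bounded $x$-interval. The equation reads
\begin{equation}\label{char}
p_t-p_x=-\sin u,\qquad q_t+q_x=\sin u .
\end{equation}
So locally $p$ is an $L^2$ function of $\xi$ plus a continuous function, and likewise for $q$ and $\eta$. In particular $p$ and $q$ have $L^2$ traces on vertical segments, which gives \eqref{bc} a meaning. The energy bound makes $u$ uniformly continuous. At each infinite end, $u$ tends to a fixed element of $2\pi\Z$, locally uniformly in $t$. Moreover $u$ is bounded, because
\begin{equation}\label{bog}
\int|2u_x\sin(u/2)|\,dx\le E[u].
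\end{equation}

We use the Lax pair of \cite{HL} in the form $\psi_x=U\psi$, $\psi_t=V\psi$, where
\begin{equation}\label{lax}
U=-\frac{ik}4\sigma_3-\frac{ip}4\sigma_2+\frac i{4k}\N(u),\qquad
V=-\frac{ik}4\sigma_3-\frac{ip}4\sigma_2-\frac i{4k}\N(u).
\end{equation}
The function $G(u)^{-1}\psi$ satisfies the pair
\begin{equation}\label{laxhat}
\hat U=\frac i{4k}\sigma_3+\frac{iq}4\sigma_2-\frac{ik}4\N(-u),\qquad
\hat V=-\frac i{4k}\sigma_3-\frac{iq}4\sigma_2-\frac{ik}4\N(-u).
\end{equation}
Thus $\hat U$ is $U$ with $(k,u,p)$ replaced by $(-1/k,-u,-q)$, and $\hat V$ is $V$ with $(k,u,p)$ replaced by $(1/k,-u,q)$. This turns each computation at $k=\infty$ into one at $k=0$.

Let $\Phi(X,Y,k)$ be the transfer matrix, defined by $\psi(X)=\Phi(X,Y,k)\psi(Y)$. It is analytic in $k\ne0$ and has determinant one. It is independent of the path also at our regularity. Indeed, near an interior point $u$ is a limit of smooth solutions in the energy norm, and the boundary is reached by continuity, since $p$ enters only through $p\,d\xi$. We put
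$$M(X,Y,k)=e^{-i\theta(X-Y)}\Phi(X,Y,k).$$

\subsection{Eigenfunctions}
We recall the Riesz--Herglotz representation \cite{RR}. Let $\phi\not\equiv0$ be analytic in $\C_+$, scalar or vector valued, with $|\phi|\le1$. As $y\downarrow0$, the measures $-\log|\phi(s+iy)|\,ds$ converge vaguely to a measure $\mu_\phi\ge0$, whose Poisson integral is at most $-\log|\phi|$. If $\phi$ is scalar and $|\phi(i\kappa)|\to1$ as $\kappa\to\infty$, then
\begin{equation}\label{riesz}
-\log|\phi(k)|=\sum_{\phi(\lambda)=0}\log\Big|\frac{k-\bar\lambda}{k-\lambda}\Big|+\frac y\pi\int\frac{d\mu_\phi(s)}{|s-k|^2}.
\end{equation}
Set $E^+(x,t)=\int_x^\infty(\frac12p^2+1-\cos u)\,dx'$, and define $E^-$ in the same way with $q$. Their mean is the energy to the right of $x$.

\begin{lemma}[Properties of $f$]\label{flemma}
Let $u$ have bounded energy. For $k\in\C_+$ there is a unique vector $f(X,k)$ such that $fe^{i\theta}$ solves the Lax pair and $f\to e_2$ as $x\to+\infty$. It is analytic in $k$, and $\overline{f(X,-\bar k)}=f(X,k)$. If $Fe^{i\theta}$ is a solution and $F$ is bounded as $x\to+\infty$, then $F$ is a multiple of $f$. Moreover:
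\begin{enumerate}[$(a)$]
\item $0\le\partial_x\log|f|\le2\im\theta_1$. In particular $0<|f|\le1$.
\item $|f(X,i\kappa)-e_2|+|f(X,i/\kappa)\mp G(u(X))e_2|\le C(E_0)\kappa^{-1/2}$ for $\kappa\ge1$ and a fixed sign.
\item As $\kappa\to\infty$, $4\kappa\log|f(X,i\kappa)|\to-E^+(X)$ and $4\kappa\log|f(X,i/\kappa)|\to-E^-(X)$.
\item $\mu_{f(X,\cdot)}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U=-i\theta_1\sigma_3+Q$. Then $Q\in L^2$ and $Q_{11}=-Q_{22}=\frac i{4k}(\cos u-1)\in L^1$. At a fixed time, consider
\begin{equation}\label{volt}
f_1(x)=-\int_x^\infty e^{2i\theta_1(x'-x)}(Q_{11}f_1+Q_{12}f_2)\,dx',\quad
f_2(x)=1-\int_x^\infty(Q_{21}f_1+Q_{22}f_2)\,dx'.
\end{equation}
On $[L,\infty)$ use the norm $b^{1/2}\|f_1\|_2+\|f_2\|_\infty$, where $b=2\im\theta_1$. By Young's inequality, the integral operator has norm at most $C(b^{-1/2}\|Q\|_2+\|Q_{11}\|_1)$. This is small for large $L$, locally uniformly in $k$. We obtain a solution of the $x$-equation which is analytic in $k$ and tends to $e_2$.

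If $F$ is another bounded solution, the constant $\det(F,f)e^{2i\theta_1x}$ tends to zero, so $F$ is a multiple of $f$. This gives uniqueness and the symmetry. By \eqref{char}, $p$ and $\N(u)-\sigma_3$ tend to zero in $L^1$ on vertical segments as $x\to\infty$. Hence $M((x,t),(x,0),k)f(x,0,k)\to e_2$, and by uniqueness the $t$-equation holds.

The Hermitian part of $U-i\theta_1$ is $\frac y4[I+\sigma_3+|k|^{-2}(I+\N)]$. Therefore
\begin{equation}\label{logder}
\partial_x\log|f|=\frac y{2|f|^2}\Big(|f_1|^2+|k|^{-2}\Big|f_1\cos\frac u2+f_2\sin\frac u2\Big|^2\Big),
\end{equation}
which gives $(a)$. For $k=i\kappa$, the operator in \eqref{volt} has norm $O(\kappa^{-1/2})$ for every $L$. This and the first equation in \eqref{volt} give the first half of $(b)$, and also $\kappa f_1\to p/2$ in $L^2$. Integrating \eqref{logder} gives the first half of $(c)$. The second halves follow from \eqref{laxhat}.

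By $(a)$, the restriction of $\mu_f$ to $\R\setminus\{0\}$ is independent of $x$. It vanishes, since $|f(X,i)|\to1$ as $x\to\infty$. By $(b)$ there is no atom at $0$.
\end{proof}

Note that $M(X,Y,k)f(Y,k)=f(X,k)$. A solution in the plane has a second eigenfunction $g$ with the analogous properties: $ge^{-i\theta}$ solves the Lax pair and $g\to e_1$ as $x\to-\infty$. Set
$$\Theta=(g,f),\qquad a(k)=\det\Theta(X,k).$$
Then $|a|\le1$, and \eqref{volt} shows that $f\to ae_2$ as $x\to-\infty$. Hence $a(i\kappa)\to1$ and $|a(i/\kappa)|\to1$ as $\kappa\to\infty$. The proof of $(c)$ gives
\begin{equation}\label{trace}
E[u]=-2\lim_{\kappa\to\infty}\kappa\log|a(i\kappa)a(i/\kappa)|.
\end{equation}

\subsection{Soliton clusters}
We recall the dressing construction; see \cite{TU}. Let $\Theta_0$ be a rational inner $2\times2$ function with $\Theta_0(\infty)=I$ and $\overline{\Theta_0(-\bar k)}=\Theta_0(k)$. For each $X$ there is a unique rational inner $\Theta(X,\cdot)$, equal to $I$ at $\infty$, such that $\Theta(X)e^{-i\theta\sigma_3}\Theta_0^{-1}$ is analytic in $k\neq0$ with determinant one. This product is the transfer matrix from $0$ to $X$ of a smooth solution $v$ of \eqref{sg}, and
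\begin{equation}\label{recover}
\N(v(X))=\Theta(X,0)\sigma_3\Theta(X,0)^{-1}.
\end{equation}
These solutions are the \emph{multisolitons}. They arise from the vacuum by one Darboux transformation for each zero $\lambda$ of $\det\Theta_0$. An imaginary zero gives a kink or antikink, and a pair $(\lambda,-\bar\lambda)$ gives a breather. The speed is $(1-|\lambda|^2)/(1+|\lambda|^2)$, so speed $\zeta$ corresponds to $|\lambda|=k_0(\zeta)$.

Solitons of equal speed need not separate, and finite energy allows infinitely many small breathers. This leads to the following definition.

\begin{definition}
A \emph{soliton cluster of speed} $\zeta\in[0,1)$ is a finite-energy solution in the plane with $a\not\equiv1$ and
\begin{equation}\label{cluster}
a(k)=\exp\Big(-\frac{2ick}{k^2-k_0^2}\Big)\prod_j\frac{k-\lambda_j}{k-\bar\lambda_j},\qquad c\ge0,\quad\lambda_j\in\C_+,\quad|\lambda_j|=k_0(\zeta).
\end{equation}
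The $\lambda_j$ are its \emph{eigenvalues}. The cluster is \emph{regular} if $c=0$ and the $\lambda_j$ are distinct.
\end{definition}

The exponential factor is a limit of eigenvalues merging at $\pm k_0$; compare the infinite-order waves of \cite{BLM}. The next lemma shows that clusters are made of solitons only.

\begin{lemma}[Structure of clusters]\label{cllemma}
Let $v$ be a finite-energy solution in the plane.
\begin{enumerate}[$(a)$]
\item If $a\equiv1$, then $v$ is a constant in $2\pi\Z$.
\item If $a$ is a finite Blaschke product, then $v$ is a multisoliton.
\item If $v$ is a cluster of speed $\zeta$, there are multisolitons $v_n$, all of whose speeds tend uniformly to $\zeta$, such that $(v_n-v,\partial_tv_n-\partial_tv)\to0$ in $H^1(\R)\times L^2(\R)$ at each time.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case $|a|=1$ a.e.\ on $\R$. Since $|f|,|g|\le1$, Hadamard's inequality shows that $\Theta$ is inner. The formula $\Theta(\bar k)^\dagger\Theta(k)=I$ continues $\Theta$ across each point of $\R\cup\{\infty\}$ near which $1/a$ is bounded, and $\Theta(X,\infty)=I$. In case $(a)$ this gives $\Theta\equiv I$, and in case $(b)$ it shows that $\Theta$ is rational. Formula \eqref{recover} holds by Lemma \ref{flemma}$(b)$. This proves $(a)$ and $(b)$.

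In case $(c)$, $\Theta$ is analytic and invertible in $\Omega=\hat\C\setminus\{|k|=k_0\}$. Let $\Theta_0$ be its value at $X=0$. The matrix Herglotz function $Z=i(I-\Theta_0)(I+\Theta_0)^{-1}$ vanishes at $\infty$, and is meromorphic and Hermitian on $\R\setminus\{\pm k_0\}$. Hence $Z=\sum_jH_j/(s_j-k)$, where the $H_j\ge0$ are summable and the real $s_j$ accumulate only at $\pm k_0$. Let $Z_n$ be the sum of the terms with $0<||s_j|-k_0|<1/n$, and set
$$\Theta_{0,n}=(i-Z+Z_n)(i+Z-Z_n)^{-1}=[2i\Theta_0+Z_n(I+\Theta_0)][2i-Z_n(I+\Theta_0)]^{-1}.$$
This function is rational and inner, and has the required symmetry and normalization. It converges to $\Theta_0$ locally uniformly in $\Omega$. So the zeros of $a_n=\det\Theta_{0,n}$ approach the circle $|k|=k_0$ uniformly.

Let $v_n$ and $\Theta_n$ be obtained from $\Theta_{0,n}$ by dressing. The second column $F$ of $\Theta_n$ satisfies \eqref{logder}, $|a_n|\le|F|\le1$, and $\kappa F_1(X,i\kappa)\to p^{v_n}/2$. By Fatou's lemma, and the same argument at $k=0$, $E[v_n]$ is at most the right side of \eqref{trace} formed with $a_n$. Thus $\limsup E[v_n]\le E[v]$.

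Fix $X$. We have $\|\Theta_n\|\le1$ in $\C_+$ and $\|\Theta_n(k)\|\le1/|a_n(\bar k)|$ in the lower half-plane. So the $\Theta_n(X,\cdot)$ form a normal family in $\Omega$; let $\tilde\Theta$ be a limit. The corresponding transfer matrices converge off the circle, hence for all $k\ne0$ by the maximum principle. It follows that $\tilde\Theta\,\Theta(X,\cdot)^{-1}$ is analytic in $\hat\C$, so it equals $I$.

By \eqref{recover} and equicontinuity, $v_n\to v$ locally uniformly, after adding multiples of $2\pi$. The bound on $E[v_n]$ upgrades the weak convergence of $\partial_xv_n$, $\partial_tv_n$, and $\sin(v_n/2)$ to convergence in $L^2(\R)$. The tails are then uniformly small, and $(c)$ follows.
\end{proof}

\section{Main results}\label{mainsec}

\subsection{Solutions with no boundary condition}

\begin{theorem}[Soliton resolution]\label{resth}
Let $u$ be a quarter-plane solution of bounded energy. There is an at most countable family $\Lambda$ of points of $D_2$, counted with multiplicity and determined by $u$, with the following property. Every sequence $t_n\to\infty$ has a subsequence for which there exist
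\begin{itemize}
\item a half-plane solution $v_0$ of bounded energy, and $J\in\{0,1,\dots,\infty\}$,
\item for each integer $1\le j\le J$, positions $x_{j,n}$ and a soliton cluster $v_j$ of speed $\zeta_j\in[0,1)$, normalized to vanish at $x=-\infty$,
\end{itemize}
such that, with $x_{0,n}=0$:
\begin{enumerate}[$(a)$]
\item $|x_{i,n}-x_{j,n}|\to\infty$ for $i\ne j$, and $x_{j,n}/t_n\to\zeta_j$ for $j\ge1$.
\item The remainder in
\begin{equation}\label{dec}
u(x,t_n+s)=v_0(x,s)+\sum_{j=1}^Nv_j(x-x_{j,n},s)+r_{N,n}(x,s)
\end{equation}
satisfies
$$\lim_{N\to J}\ \limsup_{n\to\infty}\ \sup_{x\ge0,\ |s|\le1}|r_{N,n}(x,s)|=0,$$
where $N=J$ is meant if $J$ is finite.
\item For each $j\ge0$ and $s\in\R$, the functions $u_x$ and $u_t$, evaluated at $(x_{j,n}+\cdot,t_n+s)$, converge strongly in $L^2_{\rm loc}$ to the derivatives of $v_j$.
\item The clusters with $\zeta_j>0$ are regular, and their eigenvalues together make up exactly $\Lambda$.
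\end{enumerate}
\end{theorem}
\begin{proof}
See Sections \ref{keysec}--\ref{decsec}.
\end{proof}

Thus a cluster of positive speed contains at most one kink or antikink, together with breathers of distinct frequencies. If no two solitons in $\Lambda$ share a speed, each such cluster is a single kink, antikink, or breather. Letting $x\to\infty$ in \eqref{dec} gives the balance of topological charge, $u(\infty)-v_0(\infty)=\sum_{j\ge1}v_j(\infty)$.

\begin{theorem}[Distribution of the radiation]\label{radth}
Let $u$ and $\Lambda$ be as in Theorem \ref{resth}. There is a finite measure $\mu\ge0$ on $(-1,1)$ such that
\begin{equation}\label{rad}
\lim_{t\to\infty}\int_{\zeta t}^\infty\Big(\frac{(u_x+u_t)^2}2+1-\cos u\Big)dx
=8\sum_{\lambda\in\Lambda,\ |\lambda|<k_0}\im\lambda+\frac4\pi\,\mu\big((-k_0,k_0)\big)
\end{equation}
for every $\zeta\in(0,1)$ for which the circle $|k|=k_0(\zeta)$ contains neither a point of $\Lambda$ nor an atom of $\mu$.
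\end{theorem}
\begin{proof}
See Section \ref{radsec}.
\end{proof}

\begin{remark}
The data $\Lambda$ and $\mu$ take the place of the zeros of $d(k)$ and of the measure $\frac12\log(1+|r(k)|^2)\,dk$ in \cite{HL}. Since no boundary condition is assumed, both theorems apply to each semi-infinite sine-Gordon part of any system with a conserved nonnegative energy density. Examples are junction networks, and equations on the line that differ from \eqref{sg} on a bounded interval.
\end{remark}

\subsection{Nonintegrable boundary conditions}

\begin{theorem}[Relaxation at the boundary]\label{bdth}
Let $W$ be entire, real on $\R$, and not of the form \eqref{GZ}. Let $u$ be a quarter-plane solution of bounded energy that satisfies \eqref{bc}. Then there is a static finite-energy solution $u_*(x)$ of \eqref{sg} and \eqref{bc} such that, for every $L>0$,
$$\|u(\cdot,t)-u_*\|_{H^1(0,L)}+\|u_t(\cdot,t)\|_{L^2(0,L)}\to0,\qquad t\to\infty.$$
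In particular, $v_0=u_*$ in \eqref{dec} for every sequence $t_n$.
\end{theorem}
\begin{proof}
See Section \ref{bdsec}.
\end{proof}

\begin{remark}
The function $u_*$ is a vacuum or the restriction of a standing kink or antikink. The exclusion of \eqref{GZ} cannot be dropped. If $\varkappa^2+\omega^2=1$, the breather
$$u=4\arctan\frac{\varkappa\sin\omega t}{\omega\cosh\varkappa(x-x_0)}$$
satisfies $u_x=2\varkappa\tanh(\varkappa x_0)\sin(u/2)$ at $x=0$. Further boundary breathers are given in \cite{SSW}.
\end{remark}

\begin{theorem}[Soliton resolution for given initial data]\label{robinth}
Let $W$ be as in Theorem \ref{bdth}, with $W(s)\ge-b|s|-C$ for some $0\le b<4/\pi$. Then all initial data of finite energy generate a unique global solution of \eqref{sg} and \eqref{bc}, and Theorems \ref{resth}, \ref{radth}, and \ref{bdth} apply to it. This covers
$$u_x(0,t)=hu(0,t)+H\quad(h>0,\ H\in\R)\qquad\text{and}\qquad u_x(0,t)=H\quad(0<|H|<4/\pi).$$
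\end{theorem}
\begin{proof}
Given $\sin u$, the first equation in \eqref{char} determines $p$ from the initial data. Condition \eqref{bc} becomes the ordinary differential equation $u_t=p-W'(u)$ at $x=0$. It supplies the boundary value $q=2W'(u)-p$ for the second equation in \eqref{char}. The usual contraction argument gives a unique local solution, on an interval depending only on the initial energy and on $|u(0,0)|$.

Multiplying \eqref{char} by $p$ and $q$ shows that $E[u](t)+W(u(0,t))$ is conserved. By \eqref{bog}, $E[u](t)\ge\frac4\pi|u(0,t)-u(\infty)|-8$. Hence $E[u](t)\le C'+\frac{\pi b}4E[u](t)$. So the energy and $u(0,t)$ stay bounded, and the solution is global.
\end{proof}

\section{Proof of Theorem \ref{resth}: A uniform bound}\label{keysec}
From now on, $u$ is a quarter-plane solution with energy at most $E_0$.

Let $w$ be subharmonic in $\C_+$, with $w\le Cy$ on the half-disk of radius $r$ about $0$. In that half-disk, the maximum principle gives
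\begin{equation}\label{poisson}
w(k)\le\int_0^\pi P_r(k,\varphi)\,w(re^{i\varphi})\,d\varphi,\qquad
P_r(k,\varphi)=\frac2\pi\sum_{n\ge1}\frac{\im k^n}{r^n}\sin n\varphi .
\end{equation}
For $|k|\le\rho<r$ we have $0\le P_r\le C(\rho,r)\,y\sin\varphi$.

\begin{lemma}[Uniform bound on the transfer matrix]\label{key}
Let $\rho>0$ and $0<\delta<1$. There is $C=C(E_0,\rho,\delta)$ such that the following holds for all $X,Y$ in the quarter plane and $k\in\C_+$. Here $(\xi,\eta)$ are the null coordinates of $X-Y$.
\begin{enumerate}[$(a)$]
\item If $\eta>0$ and $\rho^2\xi\le(1-\delta)\eta$, then $\log\|M(X,Y,k)\|\le Cy$ for $|k|\le\rho$.
\item If $\xi>0$ and $\eta\le(1-\delta)\rho^2\xi$, then $\log\|M(Y,X,k)\|\le Cy/|k|^2$ for $|k|\ge\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove $(a)$ first. Put $Y_s=Y+\frac s\eta(X-Y)$ for $0\le s\le\eta$. Then $M(Y_s,Y,k)$ is the fundamental matrix of a system $z'=Az$, with
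\begin{equation}\label{herm}
A+A^\dagger=\frac y2\Big[\frac\xi\eta(I+\sigma_3)-|k|^{-2}(I+\N)\Big].
\end{equation}
Write $M=M(X,Y,k)$. By \eqref{herm},
\begin{equation}\label{crude}
\log\|M\|\le\tfrac12\max(\xi,0)\,y,\qquad k\in\C_+ .
\end{equation}
So we may assume $\xi>0$. Choose $\rho<\rho_1<\rho_2$, depending only on $\rho$ and $\delta$, such that $\rho_2^2\xi\le(1-\delta/2)\eta$. For $|k|\le\rho_2$, and with $\gamma=y/|k|^2$, we have
$$\|A+A^\dagger\|\le\gamma,\qquad\operatorname{Re}\operatorname{tr}A\le-\delta\gamma/4 .$$

\emph{Step 1: Reduction of order.} One solution of the system is $f(s)=f(Y_s,k)$. Let $z$ be any solution with $|z(0)|=1$, and write $z=cf+z^\perp$ with $z^\perp\perp f$. Since $|f|\le1$,
$$|z^\perp|=\frac{|\det(z,f)|}{|f|}\le\frac{e^{-\delta\gamma s/4}}{|f|},\qquad
|c'|=\frac{|f^\dagger(A+A^\dagger)z^\perp|}{|f|^2}\le\frac{\gamma e^{-\delta\gamma s/4}}{|f|^2}.$$
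Consequently
\begin{equation}\label{reduce}
\|M\|\le\frac1{|f(0)|}+\frac{e^{-\delta\gamma\eta/4}}{|f(\eta)|}+\gamma\int_0^\eta\frac{e^{-\delta\gamma s/4}}{|f(s)|^2}\,ds .
\end{equation}
Fix $k_1\in\C_+$ with $|k_1|\le\rho_1$, and let $y_1,\gamma_1$ be the values of $y,\gamma$ there. Let $B$ be the closed disk of radius $c_1y_1$ about $k_1$, where $c_1=c_1(\rho,\delta)\le\frac1{10}$ is so small that $|k|\le\rho_2$ on $B$. On $B$ we have $\gamma_1/2\le\gamma\le2\gamma_1$ and $|\partial_s\log|f||\le\gamma_1$. With $s_j=j/\gamma_1$, \eqref{reduce} therefore gives
\begin{equation}\label{sum}
\|M\|\le C\sum_{0\le s_j\le\eta}e^{-\delta j/8}|f(Y_{s_j},k)|^{-2},\qquad k\in B.
\end{equation}

\emph{Step 2: Negative powers of $f$.} We claim that, with $\epsilon=c_2y_1\le1$ and $c_2$ small, the mean of $|f(X',\cdot)|^{-2\epsilon}$ over $B$ is bounded uniformly in $X'$ and $k_1$.

By Lemma \ref{flemma}$(b)$, there is a point $k_*$, depending only on $E_0$, with $|f(X',k_*)|\ge\frac12$. Let $-m=\max_B\log|f|$. The Green function $\log|(k-\bar k_1)/(k-k_1)|$ is at most $C$ on $\partial B$ and at least $y_1/C$ at $k_*$. The function $\log|f|\le0$ is subharmonic, so comparison in $\C_+\setminus B$ gives $m\le C/y_1$. (This is trivial if $k_*\in B$.) Let the maximum be attained at $k_2\in B$.

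We now use \cite[Theorem 4.4.5]{Ho}: if $\psi$ is subharmonic in the unit disk, $\psi<1$, and $\psi(0)=0$, then the integral of $e^{-\psi}$ over the disk of radius $\frac12$ is bounded by an absolute constant. For small $c_2$, this applies after rescaling to $\psi=2\epsilon(\log|f|+m)$ on the disk of radius $4c_1y_1$ about $k_2$. The concentric disk of half that radius covers $B$, and $|f|^{-2\epsilon}\le e^{1-\psi}$. This proves the claim.

\emph{Step 3: Conclusion.} Raise \eqref{sum} to the power $\epsilon$ and average over $B$. Since $\|M\|^\epsilon$ is subharmonic,
$$\|M(k_1)\|^\epsilon\le C\sum_{j\ge0}e^{-\epsilon\delta j/8}\le\frac C\epsilon .$$
Hence $\log\|M(k_1)\|\le Cy_1^{-3/2}$. By \eqref{crude}, we may apply \eqref{poisson} with $r=\rho_1$. For $|k|\le\rho$ this yields
$$\log\|M\|\le Cy\int_0^\pi(\sin\varphi)^{-1/2}\,d\varphi,$$
which is $(a)$.

For $(b)$, traverse the segment from $X$ to $Y$ and use the variable $-1/k$, whose imaginary part is $y/|k|^2$. The Hermitian part again has the form \eqref{herm}, with $\xi\leftrightarrow\eta$ and $\sigma_3\leftrightarrow\N$. The same proof applies.
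\end{proof}

The next lemma will rule out a loss of energy to high frequencies.

\begin{lemma}\label{semi}
Let $w_n$ be subharmonic in $\C_+$, with $w_n\le Cy/|k|^2$ for $|k|\ge2$, uniformly in $n$. Suppose that for some $\mathcal E\in\R$,
$$\limsup_nw_n(k)\le(\mathcal E+o(1))\frac y{4|k|^2}\qquad\text{as }k\to\infty\text{ in }\C_+ .$$
Then $\limsup_n\limsup_{\kappa\to\infty}4\kappa w_n(i\kappa)\le\mathcal E$.
\end{lemma}
\begin{proof}
Apply \eqref{poisson} in the variable $-1/k$. For $r\le\frac12$ it gives
$$\limsup_{\kappa\to\infty}4\kappa w_n(i\kappa)\le\frac8{\pi r}\int_0^\pi w_n(-e^{-i\varphi}/r)\sin\varphi\,d\varphi .$$
Let $n\to\infty$, using Fatou's lemma, and then let $r\to0$.
\end{proof}

\section{Proof of Theorem \ref{resth}: Limit solutions}\label{limsec}
Let $X_n=(x_n,t_n)$ with $t_n\to\infty$, and suppose that either $x_n=0$ for all $n$ or $x_n\to\infty$. Along a subsequence, $x_n/t_n\to\zeta\in[0,\infty]$ and $u(X_n+\cdot)\to v$ locally uniformly. Here $v$ is a solution with energy at most $E_0$, in the half-plane or the plane respectively. By \eqref{char}, $p$ and $q$ converge weakly in $L^2$ on horizontal and vertical segments. Hence the transfer matrices converge to those of $v$.

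By Montel's theorem and Lemma \ref{flemma}, we may also assume that
\begin{equation}\label{alpha}
f(X_n+X,k)\to\alpha(k)f^v(X,k)
\end{equation}
for all $X$, locally uniformly in $k\in\C_+$. The function $\alpha$ is analytic, $|\alpha|\le1$, and $|\alpha(i\kappa)|\to1$ as $\kappa\to\infty$. We call $(v,\alpha,\zeta)$ a \emph{limit} of $u$. It is a \emph{boundary limit} if $x_n=0$, and an \emph{interior limit} otherwise.

\subsection{The limit projection}

\begin{lemma}\label{Rlemma}
For each limit $(v,\alpha,\zeta)$ there are rank-one projections $R(X,k)$ with the following properties.
\begin{enumerate}[$(a)$]
\item $R$ is analytic in $k\in\hat\C\setminus\{|k|=k_0\}$, and bounded on compact subsets uniformly in $X$. Moreover $R(X,\bar k)=R(X,k)^\dagger$.
\item $R(X)=\Phi^v(X,Y)R(Y)\Phi^v(Y,X)$, and $Rf^v=f^v$ for $k\in\C_+$.
\item $R=\diag(0,1)-\frac{p^v}{2k}\sigma_2+O(k^{-2})$ as $k\to\infty$. If $\zeta<1$, then $G(v)^{-1}RG(v)=\diag(0,1)-\frac{kq^v}2\sigma_2+O(k^2)$ as $k\to0$.
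\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_n'$ be a much later term of the sequence, so that $\xi(X_n')/\xi(X_n)\to\infty$. The null coordinates of $X_n'-X_n$ then satisfy $\xi\to\infty$ and $\eta/\xi\to(1-\zeta)/(1+\zeta)$. For $k\in\C_+$ define
\begin{equation}\label{Rdef}
R(X,k)=\lim_{n\to\infty}\begin{cases}M(X_n'+X,X_n+X,k),&|k|<k_0,\\ M(X_n+X,X_n'+X,k),&|k|>k_0.\end{cases}
\end{equation}
By Lemma \ref{key} and Montel's theorem, the limit exists for $X=0$ along a subsequence. Both $u(X_n+\cdot)$ and $u(X_n'+\cdot)$ tend to $v$. So the limit exists for all $X$, and satisfies the first identity in $(b)$. It obeys the bounds of Lemma \ref{key}, with constants independent of $X$.

Passing to the limit in $M(X,Y)f(Y)=f(X)$ by means of \eqref{alpha} gives $Rf^v=f^v$. The determinants in \eqref{Rdef} have modulus $\exp(-\frac y2|\xi-\eta|k|^{-2}|)$, which tends to zero. So $R$ has eigenvalues $1$ and $0$, and it is a rank-one projection.

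Every rank-one projection in $\C^2$ satisfies
\begin{equation}\label{proj}
\|R-R^\dagger\|^2=\|R\|^2-1 .
\end{equation}
By Lemma \ref{key}, the right side tends to zero at every point of $\R\cup\{\infty\}$ other than $\pm k_0$. The Schwarz reflection principle, applied to $z^\dagger Rz$ for each $z\in\C^2$, gives $(a)$.

In particular $R(X,\infty)$ is an orthogonal projection, and it fixes $e_2$ by Lemma \ref{flemma}$(b)$. The coefficient $R_1$ of $1/k$ is off-diagonal, because $R^2=R$. The terms of order one in $R_x=[U,R]$, or in $R_t=[V,R]$, give $[\sigma_3,R_1+\frac12p^v\sigma_2]=0$. This proves the first half of $(c)$, and shows that $p^v$ is continuous. The second half follows from \eqref{laxhat}.
\end{proof}

\begin{lemma}[Strong convergence]\label{strong}
If $\zeta<1$, then $p(X_n+\cdot)\to p^v$ and $q(X_n+\cdot)\to q^v$ strongly in $L^2$ on each horizontal segment.
\end{lemma}

\begin{proof}
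Let $Y$ and $X$ be the left and right endpoints of the segment. Let $\mathcal E$ be the integral of $\frac12(p^v)^2+1-\cos v$ over it. It suffices to treat a subsequence along which $E^+(X_n+Y)$ converges. We construct $R$ from that subsequence. For $|k|\ge2$,
$$w_n:=\log\|M(X_n+X,X_n'+Y,k)\|\ \to\ \log\|M^v(X,Y)R(Y)\|=\log\|R(Y)\|+\log\frac{|f^v(X)|}{|f^v(Y)|}.$$
By \eqref{proj} and Lemma \ref{Rlemma}$(a)$, $\log\|R\|=O(y^2/|k|^4)$ as $k\to\infty$. By Lemma \ref{Rlemma}$(c)$, $f^v_1/f^v_2=ip^v/(2k)+O(k^{-2})$. So by \eqref{logder}, the last term is $(\mathcal E+o(1))y/(4|k|^2)$.

On the other hand, $w_n\ge\log|f(X_n+X)|-\log|f(X_n'+Y)|$. Lemmas \ref{flemma}$(c)$, \ref{key}$(b)$, and \ref{semi} now give
$$\limsup_n\,[E^+(X_n'+Y)-E^+(X_n+X)]\le\mathcal E .$$
Here $X_n'$ can be replaced by $X_n$. Thus the $L^2$ norm of $p$ does not drop in the weak limit, and the convergence is strong. For $q$, use $M(X_n'+X,X_n+Y,k)$ near $k=0$, together with \eqref{laxhat}.
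\end{proof}

\subsection{Interior limits}

\begin{lemma}\label{intlemma}
If $(v,\alpha,\zeta)$ is an interior limit, then either $v$ is a constant in $2\pi\Z$, or $\zeta<1$ and $v$ is a soliton cluster of speed $\zeta$.
\end{lemma}

\begin{proof}
We omit the superscript $v$. Let $k\in\C_+$ with $|k|\ne k_0$ and $a(k)\ne0$. The function $Rge^{-i\theta}$ solves the Lax pair and is parallel to $f$. So $Rg=cfe^{2i\theta}$ with $c$ independent of $X$. As $x\to-\infty$, the left side is bounded, while $|fe^{2i\theta}|\to\infty$. Hence $Rg=0$, and $Rz=f\det(g,z)/a$ for all $z$. By continuity,
$$|a|\,\|R\|=|f|\,|g|,\qquad k\in\C_+,\quad|k|\ne k_0 .$$
So $a$ has no zeros off the circle $|k|=k_0$. Also $\|R\|\to1$ at the real axis away from $\pm k_0$, and $\mu_f=\mu_g=0$. So $\mu_a$ is carried by $\{\pm k_0\}$. This measure is even, and it has no atom at $0$ because $|a(i/\kappa)|\to1$. By \eqref{riesz}, $a\equiv1$ if $k_0=0$, and otherwise $a$ has the form \eqref{cluster}. Lemma \ref{cllemma}$(a)$ completes the proof.
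\end{proof}

The next proof adapts the Wronskian argument for the normality of the Pad\'e table of the exponential function.

\begin{lemma}\label{reglemma}
A cluster that occurs as an interior limit with $0<\zeta<1$ is regular.
\end{lemma}

\begin{proof}
\emph{A second eigenfunction.} By Lemma \ref{key}$(a)$, there are $T_m\to\infty$ such that $e_2^TM((0,T_m),X,k)$ converges for all $X$ and $k\in D_2$, and $f_2(0,T_m,k)$ converges in $\C_+$ to a function $d\not\equiv0$. Write the first limit as the linear form $\det(\tilde g(X,k),\cdot)$. Then $\tilde ge^{-i\theta}$ solves the Lax pair and $\det(\tilde g,f)=d$. For each $\rho<1$, $\tilde g$ is bounded on $|k|\le\rho$, uniformly in $X$. As in \eqref{alpha}, we may assume that $\tilde g(X_n+X)\to\beta g^v(X)$, with $\beta$ bounded on the same sets. Thus
\begin{equation}\label{dfac}
d=\alpha\beta a^v\qquad\text{in }D_2 .
\end{equation}

\emph{Orders of vanishing.} We treat two cases together.
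\begin{enumerate}[(i)]
\item At a point $\lambda\in\C_+$ with $|\lambda|=k_0$, let $\nu$ be the order of vanishing, and put $\iota=1$.
\item At the real point $k_0$, put $\iota=0$ and $z=-1/(k-k_0)$. Consider the functions that are analytic and polynomially bounded in some half-plane $\im z>L$. Let $\nu(\phi)$ be the largest $c$ for which $e^{-icz}\phi$ is of this kind. This is the exponential factor in the canonical factorization \cite{RR}.
\end{enumerate}
In both cases, with a prime denoting $d/dk$,
$$\nu(\phi\psi)=\nu(\phi)+\nu(\psi),\qquad\nu(\phi+\psi)\ge\min(\nu(\phi),\nu(\psi)),\qquad\nu(\phi')\ge\nu(\phi)-\iota .$$
An inequality $\nu\ge c$ is preserved under locally uniform limits. In case (ii) this requires a common polynomial bound, and it follows from the Phragm\'en--Lindel\"of principle.

For a vector, let $\nu$ be the minimum over the components. Then $\nu(\ell\phi)=\nu(\phi)$ for all row vectors $\ell$ outside a line. The transfer matrices are analytic and invertible at the point considered. Hence $\nu(f(X))$ and $\nu_0:=\nu(\tilde g(X))<\infty$ are independent of $X$. Letting $x\to\infty$ shows that $\nu(f)=0$. In the same way $\nu(f^v)=\nu(g^v)=0$.

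\emph{The Wronskian.} Choose generic constant row vectors $\ell,\ell_1$, and set
$$A_n=\ell\tilde g(0)\cdot\ell_1f(X_n),\qquad B_n=\ell f(0)\cdot\ell_1\tilde g(X_n),$$
where $0$ is the origin of the $xt$-plane. The vector $(\ell\tilde g)f-(\ell f)\tilde g$ at $X=0$ equals $d$ times a constant vector. Applying $\ell_1\Phi(X_n,0)$ to it gives, with $\theta=\theta(X_n)$,
$$A_ne^{i\theta}-B_ne^{-i\theta}=d\phi_n,\qquad\phi_n\text{ analytic in }k\ne0 .$$
Take the Wronskian of both sides with $\chi_n=B_ne^{-i\theta}$:
$$2i\theta'A_nB_n+A_n'B_n-A_nB_n'=(d\phi_n)'\chi_n-d\phi_n\chi_n' .$$
The right side has order at least $\nu(d)+\nu_0-\iota$.

Divide by $t_n$ and let $n\to\infty$. Near the point considered, $A_n,B_n=O(1)$ and $A_n',B_n'=O(1/y)$, uniformly in $n$. In case (ii), $1/y\le|z|^2/L$. So the inequality passes to the limit, which is
$$\frac{i(1+\zeta)}2\Big(1-\frac{k_0^2}{k^2}\Big)\,\alpha\beta\cdot\ell\tilde g(0)\cdot\ell f(0)\cdot\ell_1f^v(0)\cdot\ell_1g^v(0).$$
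In both cases $\nu(1-k_0^2/k^2)=0$, so this function has order $\nu(\alpha\beta)+\nu_0$. By \eqref{dfac}, $\nu(a^v)\le\iota$. Case (i) says that the eigenvalues are simple. Case (ii) says that $c=0$ in \eqref{cluster}.
\end{proof}

\section{Proof of Theorem \ref{resth}: The decomposition}\label{decsec}

\subsection{The outgoing data}
Let $F=\alpha f^v(0,\cdot)$ and $\tilde F=\tilde\alpha f^{\tilde v}(0,\cdot)$ come from two boundary limits, and let $\rho<1$. By Lemma \ref{key}$(a)$,
$$|f(0,t',k)|\le e^{Cy}|f(0,t,k)|,\qquad t'>t,\quad|k|\le\rho .$$
Let $t'\to\infty$ along one sequence, and then $t\to\infty$ along the other. This gives $e^{-Cy}|F|\le|\tilde F|\le e^{Cy}|F|$. By Lemma \ref{flemma}$(a)$ and $(d)$, the functions $\alpha$ and $\tilde\alpha$ have the same zeros in $D_2$, with multiplicity, and $\mu_\alpha=\mu_{\tilde\alpha}$ on $(-1,1)$. We define $\Lambda$ to be this family of zeros and $\mu$ to be this measure.

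\subsection{Extraction of the clusters}
Let $t_n\to\infty$, and pass to a boundary limit $(v_0,\alpha_0,0)$. Set
$$\omega_n(x)=\max_{|s|\le1}|\sin(u(x,t_n+s)/2)| .$$
Suppose that $x_{0,n}=0,\dots,x_{N,n}$ have been chosen, and put
$$\epsilon_N=\lim_{L\to\infty}\limsup_n\ \sup\{\omega_n(x):|x-x_{j,n}|\ge L\text{ for }0\le j\le N\}.$$
If $\epsilon_N=0$, stop and set $J=N$. Otherwise, pass to a subsequence and choose $x_{N+1,n}$ diverging from the earlier positions, with $\omega_n(x_{N+1,n})\ge\epsilon_N/2$. We may assume that the points $(x_{N+1,n},t_n)$ define an interior limit. It is nonconstant, so it is a cluster by Lemma \ref{intlemma}. We subtract its value at $-\infty$ and denote the result by $(v_{N+1},\alpha_{N+1},\zeta_{N+1})$. If the process does not stop, take a diagonal subsequence.

By uniform continuity, each point with $\omega_n\ge\epsilon$ contributes at least $c(\epsilon)>0$ to the integral of $1-\cos u$ over the strip $|t-t_n|\le2$. This integral is at most $4E_0$. Hence $\epsilon_N\to0$.

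Part $(a)$ of the theorem holds by construction, and $(c)$ is Lemma \ref{strong}. For $(b)$, consider first the windows $|x-x_{j,n}|\le L$, $j\le N$. On each of them, $r_{N,n}$ tends to a constant in $2\pi\Z$, and for $j=0$ the constant is zero. Outside the windows, $r_{N,n}$ is within $\pi\epsilon_N+o(1)$ of $2\pi\Z$, as $n\to\infty$ and then $L\to\infty$. Since $r_{N,n}$ is continuous, $\limsup_n\sup|r_{N,n}|\le\pi\epsilon_N$ once $\epsilon_N<1$. This proves $(b)$.

\subsection{Counting the eigenvalues}
In view of Lemma \ref{reglemma}, part $(d)$ follows if we show that, for each $\lambda\in D_2$,
\begin{equation}\label{count}
\ord_\lambda\alpha_0=\sum_{j=1}^N\ord_\lambda a^{v_j}\qquad\text{whenever $\epsilon_N$ is small enough}.
\end{equation}
Take a closed disk about $\lambda$ in $\C_+$ that contains no zero of $\alpha_0$ other than possibly $\lambda$. Let $\mathcal C$ be its boundary. Since $|f|$ increases with $x$, there is $c>0$ such that $|f(x,t_n,k)|\ge2c$ for all $x\ge0$, $k\in\mathcal C$, and large $n$. For the same reason,
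\begin{equation}\label{mono}
|\alpha_ja^{v_j}|\ge|\alpha_0f^{v_0}(0,\cdot)|\qquad\text{in }\C_+ .
\end{equation}
So $\alpha_j$ and $a^{v_j}$ can vanish in the disk only at $\lambda$.

There is $\epsilon>0$ such that, for large $n$, we have $|f_1(x,t_n,\cdot)|\le c$ on $\mathcal C$ whenever $x\ge1/\epsilon$ and $\omega_n\le\epsilon$ on $[x-1/\epsilon,x+1/\epsilon]$. Otherwise there would be an interior limit that is constant for $|s|\le1$ and has $f_1^v(0,\cdot)\not\equiv0$, which is impossible.

Suppose that $\epsilon_N<\epsilon$, and take $L$ and then $n$ large. For $x$ outside the windows, $f_2(x,t_n,\cdot)$ does not vanish on $\mathcal C$. Its winding number is therefore constant on each of the intervals that the windows leave free. It is zero on the unbounded interval, since $f_2\to1$. By \eqref{alpha}, it equals $\ord_\lambda\alpha_j$ at $x_{j,n}+L$ for $j\ge0$, and $\ord_\lambda(\alpha_ja^{v_j})$ at $x_{j,n}-L$ for $j\ge1$. Adding up the jumps gives \eqref{count}. This completes the proof of Theorem \ref{resth}.

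\section{Proof of Theorem \ref{radth}}\label{radsec}
Let $\zeta$ be as in the theorem, and let $\mathcal E$ denote the right side of \eqref{rad}. Given $t_n\to\infty$, pass to a subsequence such that $(0,t_n)$ and $X_n=(\zeta t_n,t_n)$ define limits $(v_0,\alpha_0,0)$ and $(v,\alpha,\zeta)$. We must show that $E^+(X_n)\to\mathcal E$.

Put $F_0=\alpha_0f^{v_0}(0,\cdot)$. As in \eqref{mono}, $|\alpha a^v|\ge|F_0|$. By the choice of $\zeta$, neither $\alpha$ nor $a^v$ has a zero on $|k|=k_0$, and their measures have no atoms at $\pm k_0$. By Lemma \ref{intlemma}, $v$ is constant, so $f^v=e_2$.

For $|k|\le\rho<k_0$, apply Lemma \ref{key}$(a)$ to $X_n$ and $(0,t_m)$. Letting $n\to\infty$ and then $m\to\infty$ gives $|F_0|\le|\alpha|\le e^{Cy}|F_0|$. So in $|k|<k_0$, the zeros and the measure of $\alpha$ are given by $\Lambda$ and $\mu$.

For $|k|\ge\rho>k_0$, fix $L>0$ and let $M_L$ be any limit of $M((L,0),X_n,k)$. Then $\alpha M_Le_2=f(L,0,k)$. The corresponding limit of $M((L,0),X_n+X,k)$ is $M_L\diag(e^{2i\theta(X)},1)$. By Lemma \ref{key}$(b)$ it is bounded in $X$, so $M_Le_1=0$. Therefore
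\begin{equation}\label{ML}
\lim_n\|M((L,0),X_n,k)\|=\frac{|f(L,0,k)|}{|\alpha(k)|}\le e^{Cy/|k|^2},
\end{equation}
with $C$ independent of $L$. Letting $L\to\infty$, we see that $\alpha$ has no zeros and $\mu_\alpha$ has no mass in $|k|>k_0$. By \eqref{riesz},
$$-\log|\alpha(k)|=(\mathcal E+o(1))\frac y{4|k|^2},\qquad k\to\infty .$$

Lemma \ref{semi} with $w_n=\log|f(X_n,k)|$ gives $\liminf E^+(X_n)\ge\mathcal E$. Next apply it with
$$w_n=\log\|M((L,0),X_n,k)\|\ge\log|f(L,0,k)|-\log|f(X_n,k)| .$$
By \eqref{ML}, this gives $\limsup E^+(X_n)\le\mathcal E+E^+(L,0)$. Letting $L\to\infty$ proves \eqref{rad}. The measure $\mu$ is finite because $E^+\le2E_0$.

\section{Proof of Theorem \ref{bdth}}\label{bdsec}
Let $v$ be a boundary limit of $u$. The traces converge weakly, so $v$ satisfies \eqref{bc}. In this section, $p$, $q$, $V$, and $R$ are formed from $v$ and evaluated at $x=0$. Put $\phi(t)=v(0,t)$ and $\Phi(t,k)=\Phi^v((0,t),0,k)$. Lemma \ref{Rlemma} applies with $k_0=1$. In particular $p$ and $q$ are continuous, and $\phi\in C^1(\R)$.

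\subsection{Continuation to complex time}

\begin{lemma}\label{mero}
The functions $e^{i\phi(t)/2}$, $W(\phi(t))$, and $\Phi(t,i)$ extend to meromorphic functions of finite order of $t\in\C$.
\end{lemma}

\begin{proof}
Set $S=2R-I$, and for $|k|\ne0,1$ define
$$\mathcal J(t,k)=e^{i\theta_2tS(0,k)},\qquad\Psi(t,k)=\Phi(t,k)\mathcal J(t,k)^{-1}.$$
Since $\Phi S(0)=S(t)\Phi$, we have $\Psi_t=(V-i\theta_2S(t))\Psi$ and $\Psi(0,k)=I$. By Lemma \ref{Rlemma}$(c)$, $S=-\sigma_3-p\sigma_2/k+S_2/k^2+\cdots$ at $\infty$. The identity $S^2=I$ gives $(S_2)_{11}=p^2/2$. Hence
$$V-i\theta_2S=\frac i{4k}(\sigma_3-\N(\phi)-S_2)+O(k^{-2}).$$
So $\Psi$ is analytic at $\infty$, with
$$\Psi=I+\frac{\Psi_1}k+\cdots,\qquad\partial_t(\Psi_1)_{11}=\frac i4\Big(1-\cos\phi-\frac{p^2}2\Big).$$
By \eqref{laxhat}, the same computation applies to $\hat\Psi=G(\phi(t))^{-1}\Psi G(\phi(0))$ at $k=0$:
$$\hat\Psi=I+k\hat\Psi_1+\cdots,\qquad\partial_t(\hat\Psi_1)_{11}=\frac i4\Big(1-\cos\phi-\frac{q^2}2\Big).$$
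Now $p^2-q^2=4v_xv_t=4\partial_tW(\phi)$ by \eqref{bc}. Therefore
\begin{equation}\label{read}
\Psi(t,0)=G(\phi(t)-\phi(0)),\qquad(\hat\Psi_1-\Psi_1)_{11}=\frac i2\big(W(\phi(t))-W(\phi(0))\big).
\end{equation}

Let $\Sigma$ be the boundary of the annulus $\frac12<|k|<2$. The Cauchy integral splits the matrix-valued space $L^2(\Sigma)$ as $\mathcal H_+\oplus\mathcal H_-$, with bounded projections $P_\pm$. The elements of $\mathcal H_+$ extend analytically to the annulus. Those of $\mathcal H_-$ extend to the two complementary disks and vanish at $\infty$.

For real $t$, we have $\psi(t):=\Psi(t,\cdot)-I\in\mathcal H_-$ and $\Psi\mathcal J=\Phi\in\mathcal H_+$. Thus $P_-(\psi\mathcal J)=-P_-\mathcal J$. Multiplying on the right by $\mathcal J^{-1}$ and applying $P_-$, we find
\begin{equation}\label{fred}
(I-K(t))\psi(t)=-P_-\big((P_-\mathcal J)\mathcal J^{-1}\big),\qquad K(t)\psi:=P_-\big(P_+(\psi\mathcal J)\mathcal J^{-1}\big).
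\end{equation}
The operator $K(t)$ on $\mathcal H_-$ and the right side are entire in $t$, and $K(0)=0$.

On a fixed neighborhood of $\Sigma$, the functions $\mathcal J^{\pm1}$ are analytic in $k$ and bounded by $e^{C|t|}$. So on each circle of $\Sigma$, $\mathcal J$ is within $Ce^{C|t|-cn}$ of a Laurent polynomial of degree $n$. With these polynomials in place of $\mathcal J$, the map $\psi\mapsto P_+(\psi\mathcal J)$ annihilates every $\psi$ that vanishes to order $n+1$ at $0$ and $\infty$, so it has rank $O(n)$. Hence the singular values of $K(t)$ satisfy $s_j\le Ce^{C|t|-cj}$.

For a trace class operator $K$, both $|\det(I-K)|$ and $\|\det(I-K)(I-K)^{-1}\|$ are at most $\prod_j(1+s_j)$; see \cite[Chapters IV and V]{GK}. Here this product is at most $e^{C(1+|t|^2)}$. So $\tau(t)=\det(I-K(t))$ is entire of finite order, with $\tau(0)=1$. By \eqref{fred}, $\tau(t)\psi(t)$ extends to an entire $\mathcal H_-$-valued function of finite order.

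Taylor coefficients at $0$ and $\infty$ are bounded functionals on $\mathcal H_-$, and $\Phi(t,i)$ is a Cauchy integral of $\Psi\mathcal J$ over $\Sigma$. Together with \eqref{read}, this proves the lemma.
\end{proof}

\subsection{Analysis of the singularities}

\begin{lemma}\label{rigid}
If $\phi$ is not constant, then $W$ has the form \eqref{GZ}.
\end{lemma}

\begin{proof}
Let $w=e^{i\phi/2}$. If $w$ has neither zeros nor poles, then $\phi$ is a polynomial by Hadamard's theorem. Being bounded on $\R$, it is then constant. So $w$ has a zero or a pole. Since $w(t)\overline{w(\bar t)}=1$, it has a zero $t_0$, of some order $m\ge1$.

Continue $\phi=-2i\log w$ from the real axis to a punctured neighborhood of $t_0$, along a path that avoids the zeros and poles. Then $z=e^{i\phi/(2m)}$ is a local coordinate vanishing at $t_0$. Since $W$ is entire, the continuation of $W(\phi(t))$ is the meromorphic function of Lemma \ref{mero}. So $W(\phi)$ is a single-valued meromorphic function of $z$ near $0$.

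It follows that $W$ has period $4\pi m$, and that its Fourier series in powers of $z$ has only finitely many negative terms. Since $W$ is real, the series is finite. Differentiating it, we obtain
\begin{equation}\label{fourier}
W'(\phi)=\sum_jb_jz^j,\qquad b_0=0,\qquad b_{-j}=\bar b_j .
\end{equation}

Now use the $t$-equation at $k=i$. Let $\chi=G(\phi/2)^{-1}\Phi(t,i)\chi_0$, where the constant vector $\chi_0$ is chosen so that neither component of $\chi$ vanishes at $t=0$. By \eqref{lax} and \eqref{bc},
$$\chi_t=-\Big(\frac12\sigma_1\sin\frac\phi2+\frac i4W'(\phi)\sigma_2\Big)\chi,
\qquad\text{so}\qquad
16\,\frac{\partial_t\chi_1}{\chi_1}\,\frac{\partial_t\chi_2}{\chi_2}=4\sin^2\frac\phi2-W'(\phi)^2 .$$
Each $\chi_j$ is $w^{-1/2}$ times a meromorphic function. So the logarithmic derivatives have at most simple poles at $t_0$. Since $4\sin^2(\phi/2)=2-z^{2m}-z^{-2m}$, we conclude that
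$$\big(W'(\phi)-iz^{-m}\big)\big(W'(\phi)+iz^{-m}\big)=O(z^{-2}),\qquad z\to0 .$$
The two factors differ by $2iz^{-m}$. So one of them has a pole of order at least $m$, and the other is $O(z^{m-2})$. Thus $W'(\phi)=\pm iz^{-m}+O(z^{m-2})$.

Whether $m=1$ or $m\ge2$, this shows that $b_j=0$ for all negative $j\ne-m$. By \eqref{fourier}, $W'(\phi)=b_me^{i\phi/2}+\bar b_me^{-i\phi/2}$. This is \eqref{GZ}.
\end{proof}

\subsection{Final steps}
By Lemma \ref{rigid} and the hypothesis on $W$, $\phi$ is a constant $\phi_*$, and $v_x(0,t)=W'(\phi_*)$. A half-plane solution is determined by its Cauchy data on $x=0$, as one sees by integrating \eqref{char} in the $x$-direction and using Gronwall's inequality. So $v$ coincides with all its time translates. It is therefore static, and it is determined by $\phi_*$.

A static solution of finite energy satisfies $v_x^2=4\sin^2(v/2)$. Hence $\phi_*$ is a zero of the entire function $W'(s)^2-4\sin^2(s/2)$. This function is not identically zero, since $W$ is not of the form \eqref{GZ}.

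The limit points of the bounded continuous function $u(0,t)$ as $t\to\infty$ form an interval. We have shown that they lie in a discrete set, so there is only one. Consequently all boundary limits equal the same static solution $u_*$. Lemma \ref{strong} gives convergence to $u_*$ in the local energy norm, and Theorem \ref{bdth} is proved.

\end{document}
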